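# The bilinear Hilbert transform with maximal polynomial modulations has subpolynomial growth

Claude

*Autonomous unpublished manuscript*

### Abstract

Fix a degree $d$. The operator

$$\sup_{\deg P\le d}\Big|\int f(x+t)\,g(x-t)\,e^{2\pi iP(t)}\,\frac{dt}{t}\Big|,$$

maximally truncated within $N$ dyadic scales, maps $L^2\times L^2$ into $L^1$ with norm $O(N^\varepsilon)$ for every $\varepsilon>0$. Linear and quadratic terms are allowed in $P$. The same growth holds for the modulated triangular Hilbert transform on $L^p\times L^q$, $2<p,q<\infty$, both on $\mathbf R^2$ and on $\mathbf Z^2$.

## 1. Principal results

Time-frequency analysis has two basic theorems. Carleson's theorem bounds the maximally modulated Hilbert transform, and Lie [11] extended it to polynomial phases. Lacey and Thiele [10] bounded Calderón's bilinear Hilbert transform, and Lacey [9] bounded its maximal truncations. This paper concerns the operator which contains both.

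Write $e(t)=e^{2\pi it}$, and let $\mathcal P_d$ be the real polynomials of degree at most $d$. Given $0<R_0<R_1$, set $N=2+\log_2(R_1/R_0)$ and

$$C_\alpha(f,g)(x)=\sup_{P\in\mathcal P_d}\ \sup_{R_0\le\rho_0<\rho_1\le R_1}\Big|\int_{\rho_0\le|t|<\rho_1}f(x-\alpha t)\,g(x-t)\,e(P(t))\,\frac{dt}t\Big| .$$

Treating the scales one at a time gives the norm bound $O(N)$.

**1.1. Theorem.** *Let $d\ge1$, $\alpha\neq0,1$, $2\le p,q<\infty$ and $1/r=1/p+1/q$. For every $\varepsilon>0$,*

$$\|C_\alpha(f,g)\|_r\le CN^\varepsilon\|f\|_p\|g\|_q ,$$

*with $C$ independent of $R_0$ and $R_1$. If $p,q>2$, then $C$ is also independent of $\alpha$.*

A bound independent of $N$ is expected, and we do not prove one. Benea, Bernicot, Lie and Vitturi [1] proved such a bound for the phases $\lambda t^a$ with $a\ne1,2$. Linear and quadratic phases resonate with the symmetries of the bilinear operator, and lie outside their theorem.

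For general polynomials, the estimates known to us come from the simplex Hilbert transform. Zorin-Kranich [14], extending work of Tao [13], obtained $o(N)$. Durcik, Kovač and Thiele [3] improved this to $N^{1-c}$, where $c$ is exponentially small in $d$.

Our proof passes to two dimensions. Define

$$C_\triangle(F,G)(x,y)=\sup_{P\in\mathcal P_d}\ \sup_{R_0\le\rho_0<\rho_1\le R_1}\Big|\int_{\rho_0\le|t|<\rho_1}F(x+t,y)\,G(x,y+t)\,e(P(t))\,\frac{dt}t\Big| .$$

On $\mathbf Z^2$, the integral is replaced by a sum and $R_0\ge1$.

**1.2. Theorem.** *Let $d\ge1$, $2<p,q<\infty$ and $1/r=1/p+1/q$. On $\mathbf R^2$ and on $\mathbf Z^2$, for every $\varepsilon>0$,*

$$\|C_\triangle(F,G)\|_r\le C_{d,p,q,\varepsilon}\,N^\varepsilon\|F\|_p\|G\|_q .$$

The discrete statement yields a theorem of Wiener–Wintner type.

**1.3. Corollary.** *Let $S$ and $T$ be commuting invertible measure preserving maps of a probability space. Let $f,g\in L^p$ with $p>2$, and let $\varepsilon>0$. For almost every $x$, the sums*

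$$\sum_{2\le|n|<R}\frac{f(S^nx)\,g(T^nx)\,e(P(n))}{n\,(\log|n|)^{\varepsilon}}$$

*converge as $R\to\infty$, uniformly in $P\in\mathcal P_d$.*

Without modulations, the maximal triangular Hilbert transform was recently shown by OpenAI [12] to map $L^3\times L^3$ into $L^{3/2}$. We do not use that theorem. We need a different kind of estimate: the unmodulated transform exceeds $N^\varepsilon$ times a product of maximal functions only on a set of relative size $N^{-A}$, with $A$ arbitrary.

The proof of this estimate borrows several ideas. As in [12], it uses a convex trace functional which is monotone in the scale. Telescoping of energies for entangled forms goes back to Kovač [8]. As in [13, 14], it splits a function into structured, small and uniform parts. The main point here is that a polar decomposition lets us estimate the structured part at a cost independent of its rank. Only the interaction of two small parts is passed on to shorter ranges of scales.

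In the next section we define the model sums, state a pointwise bound for them, and deduce the results above. We also show that the relevant polynomials come from a list of $N^{O(1)}$ phases, each of which can be absorbed into $F$ and $G$. The last section proves the estimate for the unmodulated transform.

## 2. Model sums

We work on $\mathbf Z$, in coordinates where both functions contain the variable of summation.

### 2.1. Definitions and theorem

The symbol $\mathbf E$ denotes an average over a finite set. A dyadic interval is a set $[2^kn,2^k(n+1))\cap\mathbf Z$ with $k\ge0$. The uncentered Hardy–Littlewood maximal operator on $\mathbf Z$ is $M$.

Fix a smooth even function $\psi$, supported in $\{1/2\le|t|\le2\}$, with $\sum_{k\in\mathbf Z}\psi(2^{-k}t)=1$ for $t\neq0$. For integers $0\le a<b$, set

$$\psi_k(t)=\frac{\psi(2^{-k}t)}t,\qquad K_{a,b}=\sum_{a\le k<b}\psi_k .$$

The kernel $K_{a,b}$ is supported in $|t|\le2^b$. For finitely supported $F,G$ on $\mathbf Z^2$, the *model sum* and its maximal form are

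$$T^P_{a,b}(F,G)(x,y)=\sum_zK_{a,b}(z-x-y)\,F(x,z)\,G(y,z)\,e(P(z)),$$

$$T^{\max}=\sup_{P\in\mathcal P_d}\ \max_{a\le a'<b'\le b}|T^P_{a',b'}(F,G)| .$$

We omit the superscript when $P=0$. Put

$$\mathcal MF(x,u)=\big(M(|F(x,\cdot)|^2)(u)\big)^{1/2},\qquad \Pi(x,y)=\mathcal MF(x,x+y)\,\mathcal MG(y,x+y).$$

Suppose $b-a\le N$. Applying Hölder's inequality at each scale gives

$$T^{\max}\le CN\,\Pi,\qquad \|T^{\max}\|_r\le CN\|F\|_p\|G\|_q\quad\Big(\frac1p+\frac1q=\frac1r\le1\Big).\tag{2.1}$$

**2.2. Theorem.** *Let $\varepsilon>0$ and $A\ge1$, and let $N$ be sufficiently large in terms of $d,\varepsilon,A$. Suppose that $b-a\le N$ and $|F|,|G|\le1$, and set $m=\|F\|_2^2+\|G\|_2^2$. Then*

$$\big|\{T^{\max}>N^\varepsilon\,\Pi+N^{-A}\}\big|\le N^{-A}m .$$

### 2.2. Deduction of the principal results

*Proof of Theorem 1.2.* We first bound $T^{\max}$. By (2.1), we may assume $N$ is large. Let $|F|\le\mathbf 1_E$ and $|G|\le\mathbf 1_{E'}$. We claim that

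$$\|T^{\max}\|_r\le CN^\varepsilon|E|^{1/p}|E'|^{1/q}.\tag{2.3}$$

By (2.1), the left side is at most $CN\min(|E|,|E'|)^{1/r}$. This gives (2.3) if one of the two cardinalities exceeds the other by a factor $N^{\max(p,q)}$.

Otherwise $m\le2N^{\max(p,q)}\min(|E|,|E'|)$. Let $\mathcal R=(T^{\max}-N^\varepsilon\Pi)_+$. By (2.1), $\mathcal R\le CN$ and $\|\mathcal R\|_1\le CNm$. Theorem 2.2 therefore gives

$$\|\mathcal R\|_r^r\le CN^{1-A(r-1)}m+CN^{r-A}m .$$

Since $r>1$, this is at most $C\min(|E|,|E'|)$ when $A$ is large. Since $p,q>2$, we also have $\|\Pi\|_r\le C\|F\|_p\|G\|_q$. This proves (2.3).

The range of exponents is open. After linearizing the supremum, multilinear Marcinkiewicz interpolation [6] shows that $\|T^{\max}\|_r\le CN^\varepsilon\|F\|_p\|G\|_q$.

In the discrete operator $C_\triangle$, substitute $z=x+y+t$. The two inputs become $G(x,z-x)$ and $F(z-y,y)$, with unchanged norms. A sharp truncation differs from a suitable smooth one by $O(\Pi)$. This proves the theorem on $\mathbf Z^2$.

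On $\mathbf R^2$, first take continuous compactly supported inputs and finitely many triples $(P,\rho_0,\rho_1)$. Apply the discrete inequality on a lattice whose mesh tends to zero. Monotone convergence and density finish the proof. ∎

*Proof of Theorem 1.1.* For $p,q>2$, apply Theorem 1.2 to

$$F(x,y)=f(\alpha x+y)\,\mathbf 1_{|x|\le R+R_1},\qquad G(x,y)=g(\alpha x+y)\,\mathbf 1_{|x|\le R}.$$

For $|x|\le R$ the output equals $C_\alpha(f,g)(\alpha x+y)$. Now let $R\to\infty$.

For the remaining exponents, note that $C_\alpha(f,g)$ is at most $CN$ times the bilinear maximal function. By Theorem 1.1 of [9], it maps $L^{3/2}\times L^{3/2}$ into $L^{3/4}$ with norm $O(N)$. Combine this with the case already proved by Hölder's inequality, giving the exponents $(3/2,3/2)$ a small weight. We obtain restricted type bounds $O(N^\varepsilon)$ in a neighborhood of $(p,q)$, and [6] applies again. ∎

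*Proof of Corollary 1.3.* We may assume $p<\infty$. Let $\mathcal C_j$ be the ergodic analog of $C_\triangle(f,g)$ with $R_0=2^{2^j}$ and $R_1=R_0^2$. Theorem 1.2 and Calderón's transference principle [2] give $\|\mathcal C_j\|_{p/2}\le C2^{j\varepsilon/2}$.

By summation by parts, any segment of the series inside $R_0\le|n|<R_1$ is at most $C2^{-j\varepsilon}\mathcal C_j$, for all $P$ at once. These majorants are summable in $j$ almost everywhere. ∎

### 2.3. Combinatorics of phases

We reduce Theorem 2.2 to the case $P=0$. Let $Z$ be an interval of integers, and let $z_0=\min Z-1$. For $H\ge1$, let $\mathcal B(H)$ be the set of polynomials $\sum_{j=0}^d\theta_j(z-z_0)^j$ for which some integer $1\le n\le H$ satisfies

$$\operatorname{dist}(n\theta_j,\mathbf Z)\le H|Z|^{-j},\qquad1\le j\le d .$$

We use three facts. Here $0<\gamma<1/2$, and constants depend only on $d$.

- If $|\mathbf E_{z\in Z}e(P(z))|\ge\gamma$, then $P\in\mathcal B(\gamma^{-C})$. This is the quantitative form of Weyl's theorem, [7, Proposition 4.3].
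- We have $\mathcal B(H)\pm\mathcal B(H)\subset\mathcal B(2H^2)$.
- There are $(H/\gamma)^C$ polynomials $P'$ with this property: for each $P\in\mathcal B(H)$, some $P'$ satisfies $|e(P)-e(P')|\le\gamma$ on $Z$.

For the last fact, write $\theta_j$ modulo $1$ as a fraction with denominator $n$ plus a remainder of size at most $H|Z|^{-j}$. Then round the remainder to a multiple of $c\gamma|Z|^{-j}$.

A *split phase* on a finite product $X\times Y$ is a map $(x,y)\mapsto p_x+q_y$ with $p_x,q_y\in\mathcal P_d$. The Cauchy–Schwarz step in the next proof is the one by which Gowers [4] produces additive quadruples.

**2.4. Lemma.** *Let $|F|\le1$ on $X\times Z$, let $|G|\le1$ on $Y\times Z$, and let $0<\delta<1/2$. Call $P\in\mathcal P_d$ resonant at $(x,y)$ if*

$$|\mathbf E_{z\in Z}F(x,z)G(y,z)e(P(z))|\ge\delta .$$

*There is a list of at most $4\delta^{-10}$ split phases with the following property. Outside a set of at most $\delta|X||Y|$ pairs $(x,y)$, every resonant $P$ lies in $p_x+q_y+\mathcal B(\delta^{-C})$ for some member of the list.*

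*Proof.* Let $\delta_1=\delta^8/2$. Choose $H=\delta^{-C}$ so that $|\mathbf E_Ze(P)|\ge\delta_1$ implies $P\in\mathcal B(H)$. We build the list one member at a time.

Let $E$ be the set of pairs which have a resonant polynomial $P_{xy}$ lying outside $p_x+q_y+\mathcal B(2H^2)$ for every member chosen so far. Stop if $|E|\le\delta|X||Y|$.

Otherwise, set $P_{xy}=0$ off $E$. For a suitable function $|h|\le\mathbf 1_E$,

$$\delta^2\le\mathbf E_{x,y,z}\,h(x,y)\,F(x,z)\,G(y,z)\,e(P_{xy}(z)).$$

Two applications of the Cauchy–Schwarz inequality remove $F$ and $G$, leaving

$$\delta^8\le\mathbf E_{x,x',y,y'}\,\mathbf 1_E(x,y)\,\big|\mathbf E_z\,e(P_{xy}-P_{xy'}-P_{x'y}+P_{x'y'})\big| .$$

Fix $(x',y')$ for which the average over $(x,y)$ is at least $\delta^8$. Add the split phase $p_x=P_{xy'}-P_{x'y'}$, $q_y=P_{x'y}$ to the list. For at least $\delta_1|X||Y|$ pairs in $E$, we have $P_{xy}\in p_x+q_y+\mathcal B(H)$. At each of these pairs, say that $P_{xy}$ has been *recorded*.

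Two polynomials recorded at the same pair cannot differ by an element of $\mathcal B(H)$, since the later one would then have been ineligible. So their exponentials have correlation less than $\delta_1\le\delta^2/2$. If $n$ polynomials are recorded at one pair, their resonance and the Cauchy–Schwarz inequality give

$$n\delta\le(n+n^2\delta^2/2)^{1/2}.$$

Hence $n\le2\delta^{-2}$, and the construction stops within $2\delta^{-2}/\delta_1$ steps. ∎

*Proof of Theorem 2.2.* We use Lemma 3.1 below, which is the same statement for a single unmodulated model sum. Set $\gamma=N^{-A-2}$.

Fix $k\in[a,b)$ and a dyadic square $Q=X\times Y$ of side $2^k$. Let $Z$ consist of the integers within $2^{k+1}$ of $X+Y$, and put

$$m_Q=\sum_{X\times Z}|F|^2+\sum_{Y\times Z}|G|^2 .$$

For each $k$ we have $\sum_Qm_Q\le Cm$.

Call $P$ *active* at $(x,y)\in Q$ if $|T^P_{k,k+1}(F,G)(x,y)|\ge\gamma$. Insert the formula $\psi_k(t)=2^{-k}\int\widehat{\psi_0}(\xi)e(2^{-k}\xi t)\,d\xi$. As $\widehat{\psi_0}$ decays rapidly, an active $P$ satisfies

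$$|\mathbf E_{z\in Z}F(x,z)G(y,z)e(P(z)+2^{-k}\xi z)|\ge c\gamma\quad\text{for some }|\xi|\le C/\gamma .\tag{2.5}$$

We now discard $O(\gamma m_Q)$ points of $Q$. There are two cases.

*Case 1: $m_Q\le\gamma^54^k$.* Inequality (2.5) forces $\mathbf E_z|F(x,z)|^2\ge c\gamma^2$, and likewise for $G$. So at most $C(\gamma^{-2}2^{-k}m_Q)^2\le C\gamma m_Q$ points have an active polynomial. Discard all of them.

*Case 2: $m_Q>\gamma^54^k$.* Apply Lemma 2.4 with $\delta=\gamma^6$, and discard its exceptional set, which has at most $\gamma m_Q$ points. The polynomial $2^{-k}\xi z$ in (2.5) lies in $\mathcal B(C/\gamma)$. The second and third facts above then give a list of at most $N^{C_1}$ split phases, with $C_1=C_1(d,A)$, such that at every remaining point each active $P$ satisfies

$$|e(P)-e(p_x+q_y)|\le\gamma\quad\text{on }Z\tag{2.6}$$

for some member of the list.

For each member, and each $a'\in[a,k]$, apply Lemma 3.1 to

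$$T_{a',k+1}\big(F\,e(p_x)\mathbf 1_{X\times Z},\ G\,e(q_y)\mathbf 1_{Y\times Z}\big),$$

with $A$ replaced by $A+C_1+3$. Discard the resulting exceptional sets. Together they have at most $\gamma m_Q$ points.

Over all $k$ and $Q$, we have discarded at most $CN\gamma m\le N^{-A}m$ points. Take any other point, any $P$, and any $a\le a'<b'\le b$. If $P$ is active at no scale in $[a',b')$, then $|T^P_{a',b'}|\le N\gamma$.

Otherwise, let $k$ be the largest such scale. Its square falls under Case 2. The scales above $k$ contribute at most $N\gamma$. In the remaining sum $T^P_{a',k+1}$, the replacement (2.6) costs $CN\gamma$. Hence

$$|T^P_{a',b'}(F,G)|\le N^\varepsilon\Pi+CN\gamma\le N^\varepsilon\Pi+N^{-A}.\qquad∎$$

## 3. Almost-orthogonality across scales

It remains to prove the following distributional estimate.

**3.1. Lemma.** *Let $\varepsilon>0$ and $A\ge1$, and let $N$ be sufficiently large in terms of $\varepsilon$ and $A$. Suppose that $b-a\le N$ and $|F|,|G|\le1$. Then*

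$$\big|\{|T_{a,b}(F,G)|>N^\varepsilon\,\Pi+N^{-A}\}\big|\le N^{-A}m .$$

We test the transform on the set where it is large, using weights built from that set. Constants in this section may depend on $\varepsilon$ and $A$.

### 3.1. Weighted inequalities

We need three classical results; see [5]. They pass from $\mathbf R$ to $\mathbf Z$ by means of step functions. Let $0<\eta<1$.

- (Coifman and Rochberg.) The weight $\omega=(Mf)^{1-\eta}$ satisfies $M\omega\le C_\eta\omega$.
- (Fefferman and Stein.) For every $\omega\ge0$, $\ \sum(Mf)^{1+\eta}\omega\le C_\eta\sum|f|^{1+\eta}M\omega$.
- (Hunt, Muckenhoupt and Wheeden.) If $M\omega\le C_0\omega$, then $M$ and the truncated Hilbert transforms are bounded on $\ell^2(\omega)$, with norms depending only on $C_0$.

The last statement covers convolution with $K_{a,b}$, uniformly in $a$ and $b$. It extends coordinatewise to functions with values in a Hilbert space.

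### 3.2. The weights

Assume that the lemma fails. On the set in question, (2.1) shows that both factors of $\Pi$ lie in $[N^{-A-2},1]$. By pigeonholing, there are $\beta,\beta'\in[N^{-A-2},1]$ and a finite set $B$ with $|B|\ge N^{-A-1}m$, such that on $B$

$$\mathcal MF(x,x+y)\le\beta,\qquad\mathcal MG(y,x+y)\le\beta',\qquad|T_{a,b}(F,G)|\ge\tfrac14N^\varepsilon\beta\beta'.\tag{3.2}$$

Set $\lambda=N^{-3A-6}$. Fix $\eta\in(0,1/2)$ with $5\eta(3A+6)\le\varepsilon/4$, and an integer $D\ge4/\varepsilon$. Define

$$B_x=\{x+y:(x,y)\in B\},\qquad w(x,u)=\lambda+(M\mathbf 1_{B_x}(u))^{1-\eta}.$$

Then $\lambda\le w\le2$ and $w(x,\cdot)\ge M\mathbf 1_{B_x}$. Also, $Mw\le Cw$ in the second variable.

Let $Z_k(z)$ be the dyadic interval of length $2^k$ containing $z$. For a function $\Phi$ of $(x,z)$ and $a\le k\le b$, set

$$w_k(x,z)=\min_{u\in Z_k(z)}w(x,u),\qquad\|\Phi\|_{(k)}^2=\sum_{x,z}w_k|\Phi|^2,$$

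$$[\Phi]_k(x,z)=\max_{k\le j\le b}\big(\mathbf E_{Z_j(z)}|\Phi(x,\cdot)|^2\big)^{1/2}.$$

All three decrease as $k$ increases. For $Z=Z_k(z)$,

$$|B_x\cap5Z|\le5|Z|\,w_k(x,z),\qquad\mathbf E_Z\,w(x,\cdot)\le Cw_k(x,z).\tag{3.3}$$

Exchanging $x$ and $y$ gives a weight $w'(y,u)$. For functions of $(y,z)$, the norms $\|\cdot\|_{(k)}$ refer to $w'$. Every statement below has a symmetric counterpart. Put

$$W=\lambda^{-5\eta}\beta^2|B|,\qquad W'=\lambda^{-5\eta}\beta'^2|B| .$$

**3.4. Lemma.** *We have $\sum_{x,z}w\,[F]_a^2\le CW$.*

*Proof.* Distinguishing whether $M\mathbf 1_{B_x}\le\lambda^2$ or not, we find

$$w\le2\lambda+\lambda^{-4\eta}(M\mathbf 1_{B_x})^{1+\eta}.$$

Since $\sum[F]_a^2\le(N+1)m$, the first term contributes at most $4\lambda Nm\le4\beta^2|B|$.

For the second term, let $\omega=(\mathcal MF)^{2(1-\eta)}$. Then $[F]_a^2\le\omega$, because $|F|\le1$. Moreover $M\omega\le C\omega$. For each $x$, the Fefferman–Stein inequality and (3.2) give

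$$\sum_z(M\mathbf 1_{B_x})^{1+\eta}\,\omega(x,z)\le C\sum_{u\in B_x}\omega(x,u)\le C\beta^{2-2\eta}|B_x| .$$

Sum over $x$, and use $\beta^{-2\eta}\le\lambda^{-\eta}$. ∎

### 3.3. Main lemmas

We regard a function $\Phi$ on a finite product $X\times Z$ as the operator $\varphi\mapsto\mathbf E_{z\in Z}\Phi(\cdot,z)\varphi(z)$ from $L^2(Z)$ to $L^2(X)$. Both spaces carry probability measures, so that $\|\Phi\|_{\rm HS}^2=\mathbf E_{X\times Z}|\Phi|^2$.

A *block* is an interval of scales $I=[k',k)\subset[a,b)$. We write $K_I=K_{k',k}$ and $T_I=T_{k',k}$.

**3.5. Definition.** Let $I=[k',k)$. A function $S$ is *$I$-factored under $\Phi$* if, on each dyadic square $X\times Z$ of side $2^k$,

$$S(x,z)=\mathbf E_{x'\in X}\,u(x,x')\,v(x',z),$$

where $u$ and $v$ satisfy these two conditions:

- $\mathbf E_{x'\in X}|u(x,x')|^2\le\mathbf E_{z\in Z}|\Phi(x,z)|^2$ for every $x\in X$;
- $v$ has operator norm at most $1$ on $X\times Z'$, for every dyadic $Z'\subset Z$ of length $2^{k'}$.

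A function $U$ is *$I$-negligible* if its operator norm is at most $\lambda^{3/2}$ on each dyadic square of side $2^{k'}$.

**3.6. Lemma.** *Let $I=[k',k)$. Let $S$ be $I$-factored under $\Phi$, and let $U$ be $I$-negligible. For every finitely supported $\Psi(y,z)$,*

$$\sum_B|T_I(S,\Psi)|\le C\|\Phi\|_{(k')}\|\Psi\|_{(k')},\tag{3.7}$$

$$\sum_B|T_I(U,\Psi)|\le CN^{-1}W^{1/2}\|\Psi\|_{(k')}.\tag{3.8}$$

*If $I$ is a single scale, then (3.7) also holds with $S$ replaced by $\Phi$ itself.*

*Proof.* For each dyadic square $X\times Z$ of side $2^k$, define the $L^2(X)$-valued function

$$\Xi_{X,Z}(y,s)=\sum_{z\in Z}K_I(z-s)\,v(\cdot,z)\,\Psi(y,z).$$

For $x\in X$,

$$|T_I(S,\Psi)(x,y)|\le\sum_{Z:\ x+y\in3Z}\|u(x,\cdot)\|\ \|\Xi_{X,Z}(y,x+y)\| .$$

Sum over $B$ and apply the Cauchy–Schwarz inequality. By (3.3), the square of the first factor is at most

$$\sum_{x,Z}|B_x\cap3Z|\ \mathbf E_Z|\Phi(x,\cdot)|^2\le5\|\Phi\|_{(k)}^2\le5\|\Phi\|_{(k')}^2 .$$

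In the second factor, each pair $(y,Z)$ occurs with at most four intervals $X$. Also, $w'(y,x+y)\ge1$ on $B$. So (3.7) follows once we show, for fixed $y$, $X$ and $Z$, that

$$\sum_sw'(y,s)\,\|\Xi_{X,Z}(y,s)\|^2\le C\sum_{z\in Z}w'_{k'}(y,z)\,|\Psi(y,z)|^2.\tag{3.9}$$

Define step functions $\varphi$ and $\gamma$, vanishing off $Z$, as follows. On each dyadic $Z'\subset Z$ of length $2^{k'}$, their values are

$$\varphi=\mathbf E_{z\in Z'}\,v(\cdot,z)\Psi(y,z),\qquad\gamma=\big(\mathbf E_{Z'}|\Psi(y,\cdot)|^2\big)^{1/2}.$$

The bound on the operator norm of $v$ gives $\|\varphi\|\le\gamma$.

On each $Z'$, split $K_I(\cdot-s)$ into its mean and a remainder. The remainder is at most $C2^{k'}(2^{k'}+\operatorname{dist}(s,Z'))^{-2}$. Apply the operator norm bound to the remainder times $\Psi$. This yields

$$\|\Xi_{X,Z}(y,s)\|\le\|K_I*\varphi(s)\|+CM\gamma(s).$$

By the weighted inequalities, the left side of (3.9) is at most $C\sum_zw'(y,z)\gamma(z)^2$. The second part of (3.3) now gives (3.9).

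For (3.8), take $j\in I$. A dyadic square of side $2^j$ is a union of squares of side $2^{k'}$, so $U$ has operator norm at most $\lambda^{3/2}$ on it. By Fourier inversion, $2^j\psi_j(z-x-y)$ is a superposition, of bounded total mass, of unimodular functions of $x$ times unimodular functions of $z$. For fixed $y$, each dyadic interval of length $2^j$ in $x$ interacts with $O(1)$ such intervals in $z$, and conversely. Hence

$$\|T_{j,j+1}(U,\Psi)\|_2\le C\lambda^{3/2}\|\Psi\|_2\le C\lambda\|\Psi\|_{(k')}.$$

Sum over $j$ and apply the Cauchy–Schwarz inequality on $B$. Since $N\lambda\le N^{-1}\beta$, we obtain (3.8).

Finally, suppose $I$ is a single scale. With $Z$ ranging over dyadic intervals of length $2^{k'}$,

$$|T_I(\Phi,\Psi)(x,y)|\le C\sum_{Z:\ x+y\in5Z}\big(\mathbf E_Z|\Phi(x,\cdot)|^2\big)^{1/2}\big(\mathbf E_Z|\Psi(y,\cdot)|^2\big)^{1/2}.$$

The Cauchy–Schwarz inequality and (3.3) give the last assertion. ∎

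The next lemma is the heart of the proof. On each block, every function is the sum of a factored function, a negligible function and an error. The errors for different blocks are square summable.

**3.10. Lemma.** *Let a block $J=[a',b')$ be partitioned into blocks $I=[k'_I,k_I)$. Let $\Phi$ be finitely supported, with $[\Phi]_{a'}\le3^D$. For each $I$ there is a decomposition*

$$\Phi=S_I+U_I+E_I$$

*into finitely supported functions, where $S_I$ is $I$-factored under $\Phi$ and $U_I$ is $I$-negligible. The errors satisfy*

$$[E_I]_{k'_I}\le3[\Phi]_{a'},\qquad\sum_I\|E_I\|_{(k_I)}^2\le C\log N\ \|\Phi\|_{(a')}^2.\tag{3.11}$$

*Proof.* We start with some inequalities for matrices. Let $\tau=\lambda^4$. On $[0,\infty)$ define

$$g(\mu)=(\sqrt\mu-\sqrt\tau)_+,\qquad\kappa(\mu)=\min\big(1,\sqrt{\tau/\mu}\big),$$

so that $\sqrt\mu=g(\mu)+\sqrt\mu\,\kappa(\mu)$. Define $\phi$ by $\phi(0)=\phi'(0)=0$ and $\phi''(\mu)=1/(\mu+\tau)$. Then $0\le\phi(\mu)\le\mu\log(1+\mu/\tau)$, and

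$$\Delta(\mu',\mu):=\phi(\mu')-\phi(\mu)-\phi'(\mu)(\mu'-\mu)\ge\frac{(\mu'-\mu)^2}{2(\max(\mu,\mu')+\tau)}.$$

We claim that

$$\mu'\,(\kappa(\mu)-\kappa(\mu'))^2\le(g(\mu)-g(\mu'))^2\le4\Delta(\mu',\mu).\tag{3.12}$$

For the first inequality, put $\nu=\max(\mu,\tau)$ and $\nu'=\max(\mu',\tau)$. The left side equals $\frac{\mu'\tau}{\nu\nu'}(\sqrt\nu-\sqrt{\nu'})^2$, and the middle equals $(\sqrt\nu-\sqrt{\nu'})^2$. For the second, the middle vanishes unless $\max(\mu,\mu')>\tau$, and it never exceeds $(\mu'-\mu)^2/\max(\mu,\mu')$.

Let $\sigma,\sigma'$ be positive semidefinite matrices, with eigenvalues $\mu_j,\mu'_i$ and orthonormal eigenvectors $e_j,e'_i$. As in the usual proof of Klein's inequality, multiply (3.12) by $|\langle e'_i,e_j\rangle|^2$ and sum over $i,j$. The result is

$$\begin{aligned}\|\sigma'^{1/2}(\kappa(\sigma)-\kappa(\sigma'))\|_{\rm HS}^2&\le\|g(\sigma)-g(\sigma')\|_{\rm HS}^2\\&\le4\operatorname{tr}\big[\phi(\sigma')-\phi(\sigma)-\phi'(\sigma)(\sigma'-\sigma)\big].\end{aligned}\tag{3.13}$$

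*The decomposition.* Fix $I=[k',k)$ and a dyadic square $X\times Z$ of side $2^k$. On this square, $w_k$ depends only on $x$. Let $X'\subset X$ and $Z'\subset Z$ range over dyadic intervals of length $2^{k'}$.

Write $\Gamma_0,\Gamma_1,\Gamma_2$ for the restrictions of $\sqrt{w_k}\,\Phi$ to $X\times Z$, $X\times Z'$ and $X'\times Z'$, respectively. Set

$$\sigma=\Gamma_0\Gamma_0^*,\qquad\sigma'=\Gamma_1\Gamma_1^*,\qquad\varsigma=\Gamma_1^*\Gamma_1,\qquad\varsigma'=\Gamma_2^*\Gamma_2 .$$

Then $\sigma$ is the average of $\sigma'$ over $Z'$, and $\varsigma$ is the average of $\varsigma'$ over $X'$.

Take a polar decomposition $\Gamma_1=\sigma'^{1/2}V$ with $\|V\|\le1$. By the singular value decomposition,

$$\Gamma_1=g(\sigma')V+\Gamma_1\kappa(\varsigma).$$

Define $S_I$ and $U_I$ by

$$\sqrt{w_k}\,S_I=g(\sigma)V\ \text{ on }X\times Z',\qquad\sqrt{w_k}\,U_I=\Gamma_2\kappa(\varsigma')\ \text{ on }X'\times Z',$$

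and let $E_I=\Phi-S_I-U_I$. On $X'\times Z'$ we then have

$$\sqrt{w_k}\,E_I=(g(\sigma')-g(\sigma))V+\Gamma_2(\kappa(\varsigma)-\kappa(\varsigma')).\tag{3.14}$$

To see that $S_I$ is $I$-factored, take $u=w_k^{-1/2}g(\sigma)$, and let $v$ be the kernel of $V$ on each $X\times Z'$. The essential point is that $u$ does not depend on $Z'$. Since $g(\sigma)^2\le\sigma$,

$$\mathbf E_{x'}|u(x,x')|^2\le w_k^{-1}\sigma(x,x)=\mathbf E_Z|\Phi(x,\cdot)|^2 .$$

The function $U_I$ is $I$-negligible, because $\|\Gamma_2\kappa(\varsigma')\|\le\sqrt\tau=\lambda^2$ and $w_k\ge\lambda$.

Both $V$ and $\kappa(\varsigma')$ are contractions. So for each $x$,

$$\mathbf E_{Z'}|S_I(x,\cdot)|^2\le\mathbf E_Z|\Phi(x,\cdot)|^2,\qquad\mathbf E_{Z'}|U_I(x,\cdot)|^2\le\mathbf E_{Z'}|\Phi(x,\cdot)|^2 .$$

Thus $[S_I]_{k'}$ and $[U_I]_{k'}$ are both at most $[\Phi]_{k'}$. This proves the first part of (3.11).

*The energy.* Define

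$$\mathcal E_k=\sum_{|X|=|Z|=2^k}|X||Z|\operatorname{tr}\phi(\Gamma\Gamma^*),\qquad\Gamma=\big(\sqrt{w_k}\,\Phi\big)\big|_{X\times Z}.$$

Apply (3.13) to $(\sigma,\sigma')$ and to $(\varsigma,\varsigma')$, and average over $Z'$ and $X'$. The linear terms vanish, and $\operatorname{tr}\phi(\sigma')=\operatorname{tr}\phi(\varsigma)$. From (3.14) we obtain

$$\mathbf E_{X\times Z}\,w_k|E_I|^2\le8\big(\mathbf E_{X',Z'}\operatorname{tr}\phi(\varsigma')-\operatorname{tr}\phi(\sigma)\big).$$

Replacing $w_k$ by the larger weight $w_{k'}$ increases $\varsigma'$ in the operator order, and so increases $\operatorname{tr}\phi(\varsigma')$. Summing over the squares gives

$$\|E_I\|_{(k)}^2\le8(\mathcal E_{k'}-\mathcal E_k).$$

The sum over $I$ telescopes to at most $8\mathcal E_{a'}$. Every eigenvalue occurring in $\mathcal E_{a'}$ is at most $2\cdot9^D$. Therefore $\mathcal E_{a'}\le\log(1+2\cdot9^D/\tau)\,\|\Phi\|_{(a')}^2$, which proves the second part of (3.11). ∎

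*Proof of Lemma 3.1.* Let $L=\lceil N^{1/D}\rceil$. Choose partitions $\mathcal J_0,\dots,\mathcal J_D$ of $[a,b)$ into blocks as follows. The partition $\mathcal J_0$ has one member. Each member of $\mathcal J_{n-1}$ is a union of at most $L$ members of $\mathcal J_n$. The members of $\mathcal J_D$ are single scales.

Attach a pair $(F_I,G_I)$ to each member of each partition, starting with $(F,G)$. Given $(F_J,G_J)$ with $J\in\mathcal J_{n-1}$, apply Lemma 3.10 and its symmetric counterpart. For $I\in\mathcal J_n$ inside $J$, this gives

$$F_J=S_I+U_I+F_I,\qquad G_J=S_I'+U_I'+G_I,$$

where $F_I$ and $G_I$ are the errors. Inductively $[F_I]_{k'_I}\le3^n[F]_a\le3^D$, so the hypothesis of Lemma 3.10 holds at every stage.

Write $\|F_I\|=\|F_I\|_{(k'_I)}$. We claim that

$$\sum_{I\in\mathcal J_n}\|F_I\|^2\le C(\log N)^nW,\qquad\sum_{I\in\mathcal J_n}\|G_I\|^2\le C(\log N)^nW'.\tag{3.15}$$

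For $n=0$, this follows from Lemma 3.4. In the inductive step we must pass from the weight $w_{k_I}$ in (3.11) to $w_{k'_I}$. Their difference is nonnegative, and is constant in $z$ on dyadic intervals of length $2^{k'_I}$. Hence

$$\|F_I\|^2\le\|F_I\|_{(k_I)}^2+9^D\sum_{x,z}(w_{k'_I}-w_{k_I})\,[F]_a^2 .$$

As $I$ ranges over $\mathcal J_n$, the differences of weights add up to at most $w$. So (3.11) and Lemma 3.4 give (3.15).

Now $T_J=\sum_{I\subset J}T_I$, and by bilinearity

$$T_I(F_J,G_J)=T_I(S_I,G_J)+T_I(F_I,S'_I)+T_I(U_I,G_J)+T_I(F_I,U'_I)+T_I(F_I,G_I).$$

By Lemma 3.6, the absolute values of the first four terms, summed over $B$, total at most

$$C\big(\|F_J\|+\|F_I\|\big)\|G_J\|+CN^{-1}\big(W^{1/2}\|G_J\|+W'^{1/2}\|F_I\|\big).$$

Sum over the at most $N$ members of $\mathcal J_n$. Each $J$ occurs at most $L$ times. By (3.15) and the Cauchy–Schwarz inequality, the total is at most $CL(\log N)^D(WW')^{1/2}$.

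The fifth term is passed to the next partition. After $D$ steps only single scales remain. The last assertion of Lemma 3.6, together with (3.15), bounds their total by the same quantity. Altogether,

$$\sum_B|T_{a,b}(F,G)|\le CL(\log N)^D\lambda^{-5\eta}\,\beta\beta'|B|\le CN^{\varepsilon/2}(\log N)^D\,\beta\beta'|B| .$$

For large $N$, this contradicts (3.2). ∎
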